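\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bF}{\mathbf F}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\aut}{\operatorname{aut}}

\title{A hitting time theorem for the square of a Hamilton cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zhukovskii proved that the square of a Hamilton cycle appears in the random graph process after $(1+o(1))\frac{\sqrt e}{2}n^{3/2}$ steps. We prove that it appears within $O(\sqrt n)$ steps of the moment when an explicit combination of small subgraph counts changes sign, and that the difference has Gumbel fluctuations of order exactly $\sqrt n$. At the hitting time, the number of squares of Hamilton cycles converges in distribution to $2^\xi$, where $\xi$ is Poisson with mean $e/2$.
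\end{abstract}

\maketitle

\section{Introduction}

The {\it random graph process} $G_0\subset G_1\subset\dots\subset G_N$, $N=\binom n2$, adds the edges of the complete graph on $[n]$ in a uniformly random order. The {\it hitting time} of an increasing property is the first $m$ for which $G_m$ has it. Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS} and Bollob\'as~\cite{Bol} proved that whp\footnote{With probability tending to 1 as $n\to\infty$.} the process becomes Hamiltonian exactly when its minimum degree reaches two. In this paper we find the statistic that governs the hitting time for the {\it square} of a Hamilton cycle, in which vertices at distance at most two along the cycle are adjacent. We show that
\begin{itemize}
\item counts of subgraphs on $O(\ln^2n)$ vertices predict this hitting time up to $O(\sqrt n)$ steps;
\item the error of the prediction follows a Gumbel law;
\item with probability tending to $e^{-e/2}$, the first square of a Hamilton cycle appears alone.
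\end{itemize}

\subsection{Thresholds.}
Let $F$ be the square of the cycle $(1,2,\dots,n)$, let $X(G)$ be the number of copies of $F$ in $G$, and let $p_c(F)$ be the value of $p$ at which $G(n,p)$ contains a copy with probability $1/2$. K\"uhn and Osthus~\cite{KO} showed that $p_c(F)=n^{-1/2+o(1)}$. Kahn, Narayanan, and Park~\cite{KNP} established the order $n^{-1/2}$ and conjectured the following statement.

\begin{theorem}[Zhukovskii~\cite{Zh}]\label{th:Zh}
The threshold is sharp, and $p_c(F)=(1+o(1))\sqrt{e/n}$.
\end{theorem}

The paper~\cite{Zh} also treats higher powers of cycles (see also~\cite{MPPS}) and many other regular graphs. It ends with the problem of obtaining results as precise as those known for Hamilton cycles. Theorem~\ref{th:Zh} locates the hitting time up to $o(n^{3/2})$ steps.

The closest result at the level of precision that we seek is due to Chin~\cite{Chin}, who found the limit distribution of the number of non-linear Hamilton cycles in random hypergraphs at their threshold. There the second moment exceeds the squared mean by a bounded factor. For $F$ this factor is $e^{\Omega(\sqrt n)}$.

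\subsection{Hitting time.}
We identify graphs with their edge sets. Let $\bF$ be a uniformly random copy of $F$ on $[n]$ and let $q(H):=\Prob(H\subset\bF)$. A {\it squared path} is the square of a path with at least one edge. A {\it bowtie} is a union of two squared paths, its {\it halves}, that have exactly one common vertex.

Set $K:=\lceil\ln^2n\rceil$. Let $\cC$ consist of the connected graphs $H\subset K_n$ with $v(H)\le K$ vertices such that either $H$ is a bowtie, or $H$ embeds in $F$ and has at least $2v(H)-4$ edges. Put $q_2(H):=q(C)q(C')$ if $H$ is a bowtie with halves $C,C'$, and $q_2(H):=0$ otherwise. Our statistic is
$$
\Phi_p(G):=\sum_{H\in\cC}\psi(H)\prod_{f\in H}\Big(\frac{\mathbf 1_{f\in G}}{p}-1\Big),\qquad\psi:=q-q_2 .
$$
Define $p_*$ by
$$
\frac{(n-1)!}{2}\,p_*^{2n}=\exp\Big(\frac\Lambda2\sqrt{\frac ne}\Big),\qquad \Lambda:=8+\frac6e+\frac4{e^2}+\frac2{e^2(e-1)},
$$
and let $m_\pm:=p_*N\pm n^{3/4}\ln n$. We compare the moments
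$$
\tau:=\min\{m: X(G_m)>0\}\qquad\text{and}\qquad\hat\tau:=\min\{m\ge m_-:\Phi_{p_*}(G_m)\ge0\}.
$$

\begin{theorem}\label{th:hit}
There is a deterministic sequence $a_n=\Theta(1)$ such that, for every fixed $t\in\mathbb R$ and every fixed integer $k\ge0$,
$$
\Prob\Big(\tau>\hat\tau+t\,\frac{\sqrt{en}}4,\ \ X(G_\tau)=2^k\Big)=\exp\big(-a_ne^{t-e/2}\big)\cdot e^{-e/2}\frac{(e/2)^k}{k!}+o(1).
$$
\end{theorem}

The proof shows that this law persists after conditioning on the whole graph at a moment $\Theta(n^{0.8})$ steps later. So no function of that later graph predicts $\tau$ with error $o(\sqrt n)$. The same statistic counts the copies once there are many of them.

\begin{theorem}\label{th:count}
Let $b_n\to\infty$. Whp $X(G_m)=(1+o(1))\,a_n\exp(\Phi_{p_*}(G_m))$ simultaneously for all $m$ with $\tau+b_n\sqrt n\le m\le m_+$.
\end{theorem}

\begin{corol}\label{cor}
$p_c(F)=\sqrt{e/n}+\frac{\Lambda}{4n}+O(n^{-5/4})$.
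\end{corol}

Zhukovskii~\cite{Zh} asks whether $p_c(F)$ is at most the sum of the expectation threshold of $F$ and the threshold for having no isolated vertices. The former is at least $\sqrt{e/n}$ and the latter is $(1+o(1))\ln n/n$, so the answer is yes for large $n$.

\subsection{Proof strategy.}
We use neither fragmentation nor Theorem~\ref{th:Zh}. In the dense version of small subgraph conditioning~\cite{RW}, used in~\cite{Chin}, one multiplies $X$ by the exponential of a combination of signed subgraph counts before computing the second moment. Our combination has variance of order $\sqrt n$ and growing degree, which makes its exponential moments hard to handle. We replace $e^{s\Phi}$ with a polynomial $U_s$, a signed sum over vertex-disjoint families of members of $\cC$.

The main step says that a product of three such polynomials is almost constant when their parameters add up to zero. It also says that the low degree part of $X/\E X$ can play the role of $U_1$. Applying this along $s=1,-\frac12,\frac14,\dots$ identifies the low degree part. The high degree part is bounded by a second moment with the weight $U_{-1/2}^2$. This describes all copies of $F$ slightly after $\tau$. We then delete edges at random; subsampling is used in a similar way in~\cite{Chin}.

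We work in the orthogonal basis of Janson~\cite{Jan} and use the classical polymer expansion~\cite{GK}. Wee and Mao~\cite{WM} applied cluster expansions to the likelihood ratio of a planted matching.

\subsection{Organisation.}
Section~\ref{sc:sub} counts subgraphs of $F$ and intersections of its copies. Section~\ref{sc:diag} bounds sums over overlapping families of subgraphs. The low and the high degree parts are treated in Sections~\ref{sc:low} and~\ref{sc:high}. The theorems are proved in Section~\ref{sc:proof}, and Section~\ref{sc:open} lists open questions.

\subsection{Notation.}
A graph $H$ has $|H|$ edges, $v(H)$ non-isolated vertices, $c(H)$ non-trivial components, and $\aut(H)$ automorphisms. Its rank is $\rk(H):=v(H)-c(H)$ and its {\it deficit} is
$$
d(H):=2\rk(H)-|H| .
$$
The deficit is submodular, because the rank is. The letter $A$ denotes a large constant that may change from line to line. The symbols $O_P$ and $o_P$ refer to boundedness and convergence in probability. We often use $\binom vb\le\delta^{-b}e^{\delta v}$, valid for all $\delta>0$. Set $D:=n^{0.55}$ and $D_0:=n^{0.52}$.

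In Sections~\ref{sc:sub}--\ref{sc:high}, $p=\sqrt{e/n}+O(1/n)$, $\bG\sim G(n,p)$, and $X=X(\bG)$. Thus $\ln\E X=O(\sqrt n)$. Let $\kappa:=1/p-1$, so that $\kappa^2/n=1/e+O(n^{-1/2})$. Put $y_f:=\mathbf 1_{f\in\bG}/p-1$ and $y_H:=\prod_{f\in H}y_f$. The $y_H$ are orthogonal and $\E y_H^2=\kappa^{|H|}$. We write $\bar y_H$ for the average of $y_{H'}$ over the copies $H'$ of $H$ in $K_n$.

\section{Subgraphs and overlaps}\label{sc:sub}

A {\it block} is a connected graph with at least one edge and fewer than $n/2$ vertices that embeds in $F$.

An edge of $F$ lies in two triangles if and only if it belongs to the underlying cycle. Applying this to the two middle edges of a squared path on five vertices gives the following fact:
\begin{equation}\label{eq:mono}
\text{a squared path in $F$ on at least five vertices follows consecutive vertices of the cycle.}
\end{equation}

\begin{claim}\label{cl:basic}
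Let $0<\delta<1$.
\begin{enumerate}
\item[(a)] A subgraph of $F$ on $2\le v<n/2$ vertices has at most $2v-3$ edges, with equality only for squared paths. In particular, blocks have positive deficit, and at least four edges leave every non-empty set of fewer than $n/2$ vertices.
\item[(b)] A vertex of $F$ lies in at most $\binom{4v}{2d+4}\le(4/\delta)^{2d+4}e^{\delta v}$ connected subgraphs with $v$ vertices and deficit $d$.
\item[(c)] A vertex-disjoint union $T$ of blocks has at most $(16/\delta)^{6d}e^{\delta v(T)}$ subgraphs of deficit $d$.
\item[(d)] Let $J$ have maximum degree at most $4$ and let $C$ be connected. At most $A^{d(C)+5t+3}$ embeddings of $C$ in $F\cup J$ send a given vertex to a given place, $t$ given edges to $J$, and all other edges to $F$. Here $A$ is absolute.
\end{enumerate}
\end{claim}

\begin{proof}
(a) The subgraph misses two consecutive vertices of the cycle, so its vertices are linearly ordered. The first has no earlier neighbours, the second has at most one, and the others have at most two. For $v\ge3$, equality forces the vertices to be consecutive.

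(b) Run a breadth-first search and record which of the $4v$ half-edges at the vertices of the subgraph are used. Exactly $2d+4$ are not, and the record determines the subgraph.

(c) Such a subgraph $I$ has at most $4v(I)-2|I|=2d+4c(I)\le6d$ vertices of degree $1$, $2$ or $3$, and each component contains one. These vertices and the edges at them determine $I$.

(d) Let $t=0$ first, and assume $C\subset F$. The case $C=F$ follows from~\eqref{eq:mono}. Otherwise, at most $b=2d(C)+4$ vertices of $C$ have degree below four, and the remaining vertices form at most $b$ arcs of the cycle. Contract those arcs that have at least five vertices. At most $5b$ nodes remain. Embed them in a connected order; by~\eqref{eq:mono}, each has at most eight possible images.

For general $t$, delete the $t$ edges. This leaves at most $t+1$ components, of total deficit at most $d(C)+t$. Each is reached from an earlier one in at most four ways.
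\end{proof}

It follows that $\cC$ has $v^{O(1)}$ isomorphism types on $v$ vertices, and that, for $H\in\cC$,
\begin{equation}\label{eq:q}
q(H),\,q_2(H)=O(n^{1-v(H)}),\qquad n^{1-v(H)}\kappa^{|H|}\le(A/\sqrt n)^{d(H)}e^{-0.9v(H)}.
\end{equation}
Squared paths have deficit $1$ and the other members of $\cC$ have deficit $2$. The graph $F$ has $2n$ edges and $n$ squared paths of each order $3\le v\le K$. Squared paths of orders $2,3,4,5,6,\dots$ have $2,6,4,2,2,\dots$ automorphisms. Therefore
\begin{equation}\label{eq:lambda}
\lambda:=\sum_{C\in\cC:\ d(C)=1}q(C)^2\kappa^{|C|}=\Lambda\sqrt{n/e}+O(1),\qquad\E\,\Phi_p(\bG)^2=\lambda+O(1).
\end{equation}

The next claim orders components as in~\cite{KNP,Zh}.

\begin{claim}\label{cl:ext}
A graph $S\subset F$ lies in at most $(n-\rk(S))!\prod_CA^{d(C)+3}$ copies of $F$, where $C$ runs over the non-trivial components of $S$.
\end{claim}

\begin{proof}
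Each copy corresponds to $2n$ permutations of $[n]$ that map $S$ into $F$. Order the $n-\rk(S)$ components, including isolated vertices, by their least images, and embed them in this order. The next component $C$ must cover the least free position. If $C$ is not the first component, the preceding position is occupied, so the vertex placed there has degree below four in $C$. This vertex can be chosen in at most $2d(C)+4$ ways, or $n$ ways for the first component. Now apply Claim~\ref{cl:basic}(d).
\end{proof}

The {\it swap} at position $t$ exchanges $t$ and $t+1$ in the cyclic order. It replaces the edges $\{t-2,t\}$, $\{t+1,t+3\}$ with its two {\it chords} $\{t-2,t+1\}$, $\{t,t+3\}$. A copy $F'$ is {\it near} $F$ if $|F'\setminus F|<n/\ln n$. It is {\it simple} if it is obtained by a set of disjoint swaps and $F'\setminus F$ consists of their chords.

\begin{lemma}\label{lm:overlap}
{\rm(i)} $\sum_{D/2<\ell\le2n-n/\ln n}p^{-\ell}\,\Prob(|F\cap\bF|=\ell)\le\exp(-n^{0.54})$.

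{\rm(ii)} For every constant $B>0$, the sum of $(Bp)^{|F'\setminus F|}$ over the copies $F'$ near $F$ is $O(1)$. The copies that are not simple contribute $o(1)$.
\end{lemma}

\begin{proof}
(i) Let $S\subset F$ have $\ell$ edges, rank $r$, and deficit $d=2r-\ell$. At most two components of $S$ are not blocks, and each has deficit at least $-2$. So $d\ge-4$. Since $\ell\le2v(S)\le4r$,
$$
\frac{r(n-r)}n+d\ge\frac{r(2n-\ell)}{2n}-4\ge\frac{\ell}{16\ln n}+\frac{v(S)}{8\ln n}-4 .
$$
As $m!(e/m)^m$ increases with $m$, we have $(n-r)!/n!\le(e/n)^re^{-r(n-r)/n}$. Claim~\ref{cl:ext} now gives
$$
p^{-\ell}q(S)\le\exp\Big(O(\sqrt n)-\frac\ell{16\ln n}\Big)\prod_C(ep)^{d(C)}A^{d(C)+3}e^{-v(C)/(8\ln n)} .
$$
By Claim~\ref{cl:basic}(b) with $\delta=1/(16\ln n)$, the factors of this product, summed over all connected $C\subset F$, give at most $\sqrt n\ln^{O(1)}n$. Hence the sum of the product over all $S$ is at most $\exp(\sqrt n\ln^{O(1)}n)$, and (i) follows.

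(ii) Let $F'\ne F$ be near $F$, $S:=F\cap F'$, and $j:=|F\setminus F'|$. Edges of $F\setminus F'$ are {\it lost} and edges of $F'\setminus F$ are {\it new}. Every vertex meets equally many of each kind.

A {\it clean arc} is a maximal arc of at least five vertices that meet no lost edge. The arcs between consecutive clean arcs are {\it zones}; let there be $k$ of them. Each lost edge lies in a zone. A zone $Q$ with $j_Q$ lost edges has at most $10j_Q$ vertices. So there are at most $\binom nkA^j$ choices of $S$.

Let $Q^+$ be $Q$ together with the two nearest vertices on each side. Let $z_Q$ be the number of components of $S[Q^+]$ inside $Q$, isolated vertices included. Call $Q$ a {\it cut} if the two end pairs lie in different components of $S[Q^+]$. We claim that
\begin{equation}\label{eq:zone}
j_Q\ge2z_Q+2+\mathbf 1_{Q\text{ is a cut}} .
\end{equation}
At least four lost edges leave each component inside $Q$. If $Q$ is a cut, at least three leave each of the two other components, since $F[Q^+]$ has three edge-disjoint paths between the end pairs. If $Q$ is not a cut and $z_Q\ge1$, at least four leave the only other component. This proves~\eqref{eq:zone} unless $S[Q^+]$ is connected.

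Suppose that it is connected. By~\eqref{eq:mono}, clean arcs are also arcs of the cycle underlying $F'$. Hence $Q$ lies in a single gap $W$ between clean arcs of that cycle, and $W$ has the same end pairs as $Q$. If $W\ne Q$, then at least four new edges join $W\setminus Q$ to $Q$, so $j_Q\ge2$.

If $W=Q$, the zone is permuted non-trivially. Let $a<b$ be the first and the last moved positions, now occupied by $u$ and $u'$. Then $\{a-2,a\}$ and $\{b,b+2\}$ are lost, while $\{a-2,u\}$ and $\{u',b+2\}$ are new. This completes the proof of~\eqref{eq:zone}. Moreover, if $j_Q=2$ here, then comparing degrees gives $u=b$. The edge $\{a-1,b\}$ of $F'$ is not new, so $b=a+1$ and the permutation is a swap.

Let $k_1$ be the number of cuts and $z:=\sum_Qz_Q$. Then $n-\rk(S)\le z+k_1+1$. By Claim~\ref{cl:ext}, at most $A^jz!\,k_1!$ copies contain $S$. Given values of $j,k,k_1,z$ therefore contribute at most
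$$
\binom nkk_1!\,j^z(Ap)^j\le\frac{(A^2np^2)^{k-k_1}}{(k-k_1)!}\,(A^3np^3)^{k_1}\Big(\frac{A^2np^2}{\ln n}\Big)^z(Ap)^{j-2k-k_1-2z}.
$$
The last exponent is non-negative by~\eqref{eq:zone}, and the last three bases tend to zero. So the sum is $O(1)$, and all but $o(1)$ of it comes from $k_1=z=0$, $j=2k$. In that case every $S[Q^+]$ is connected, so each zone is a whole gap and is changed by a swap.
\end{proof}

\section{Diagrams}\label{sc:diag}

A set of swaps is {\it scattered} if their positions are at pairwise distances more than $n^{0.6}$. Fix an integer $i\ge0$, on which constants may depend. Let $Y$ be the set of chords of $i$ scattered swaps. All estimates are uniform in $Y$.

A {\it marked block} is a copy of a connected subgraph of $F\cup Y$ that has at most $3D$ edges and contains a chord. Its chords are distinguished, and there are at most two of them. So each subgraph $I$ of a marked block has $d(I)\ge c(I)-2$. For a large constant $B$, put
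$$
u(C):=B^{d(C)+3}n^{1-v(C)}\ \text{ for a block},\qquad u(C):=B^{d(C)+3}n^{-v(C)}\ \text{ for a marked block}.
$$
Let $S$ have at most $3D$ edges. By Claim~\ref{cl:basic}(d), the probability that $S$ lies in a random copy of $F\cup Y$, with prescribed edges as chords, is at most $e^{o(v(S))}\prod_Cu(C)$, where $C$ runs over the components of $S$.

A {\it system} is a connected multigraph $\Gamma$ represented as a union of at most $12$ subgraphs $T_a$, called {\it layers}. The components of each layer are blocks or marked blocks, with at most $4i$ marked ones in total. Summing over all these components, define the {\it size} $V:=\sum_Cv(C)$ and the {\it cost} $\sum_Cd(C)-d(\Gamma)$.

A {\it diagram} is a system of size $O(D)$ in which every edge lies in at least two layers. Its {\it value} is
$$
e^{V/10}\,n^{v(\Gamma)}\kappa^{-|\Gamma|}\prod_Cu(C)\kappa^{|C|}.
$$
We allow the layers to be divided into two {\it sides}, each with a connected union. An undivided system has only one side.

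List the blocks of the first side in breadth-first order, starting from a marked block if there is one. That is, scan the vertices of the listed blocks one by one, and append the unlisted blocks through the current vertex. Then do the same within the second side, starting from a block that meets the first side. Denote the list by $C_1,\dots,C_k$. For $l\ge2$, let $I_l$ be the intersection of $C_l$ with $C_1\cup\dots\cup C_{l-1}$. Let it have $c_l\ge1$ components, isolated vertices included. Counting vertices and edges shows that
\begin{equation}\label{eq:cost}
\text{cost}=\sum_{l\ge2}d(I_l)+2g,\qquad\text{where }g:=\sum_{l\ge2}(c_l-1).
\end{equation}
Put $h:=\sum_{l\ge2}\big(d(I_l)+2\cdot\mathbf 1_{C_l\text{ is marked}}\big)$. Each summand is at least $c(I_l)$. In particular, $h\ge1$ for a diagram.

\begin{lemma}\label{lm:diag}
The total value of the isomorphism classes of diagrams with given $V,h,g$ is at most
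$$
n\,(A/\sqrt n)^h(AV/n)^ge^{-V/4}.
$$
For diagrams in which $C_1$ is marked, the initial factor $n$ can be omitted.
\end{lemma}

\begin{proof}
Every subgraph of a layer has deficit at least $-O(1)$. Adding the layers one at a time and using submodularity, we get $d(\Gamma)\le\sum_Cd(C)-d(T_a\cap T_b)+O(1)$ for all $a\ne b$. By~\eqref{eq:cost}, $d(T_a\cap T_b)=O(h+g)$. Since $T_a=\bigcup_{b\ne a}(T_a\cap T_b)$, submodularity also gives
$$
k\le\sum_C(d(C)+3)=O(h+g).
$$
Substitute $|C|=2v(C)-2-d(C)$, and the same identity for $\Gamma$, into the value. As $V\ge2v(\Gamma)$ and $\kappa^2/n\to1/e$, the value is at most $nA^{h+g}n^{-h/2-g}e^{-V/3}$. If $C_1$ is marked, we gain another factor $1/n$.

It remains to show that there are at most $A^{h+g}e^{O(\delta)V}V^g$ diagrams, for a small constant $\delta$ and $A=A(\delta)$. We use Claim~\ref{cl:basic}, after specifying and deleting the $O(1)$ chords where necessary. Each of the following steps has at most $A^{h+g}e^{O(\delta)V}$ outcomes, apart from the factor $V^g$ in the third.
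\begin{enumerate}
\item Choose the list of the isomorphism types of the blocks, and their layers.
\item For all $a\ne b$, choose $T_a\cap T_b$ as a subgraph of $T_a$.
\item Choose a vertex of $C_l$ in each component of each $I_l$, including the vertex through which $C_l$ was found. Identify these vertices with earlier ones. For the vertices through which blocks were found, it suffices to record how many blocks were appended at each step of the scan, and where the second side starts. Each of the other $g$ vertices has at most $V$ options.
\item Whenever a vertex of $T_a$ is known to coincide with a vertex of $T_b$, the components of $T_a\cap T_b$ through them coincide too. Choose the isomorphism between them, once for each component, using Claim~\ref{cl:basic}(d).
\end{enumerate}
By induction on $l$, step (4) extends the identification of one vertex to its whole component of $I_l$. So these data determine the diagram.
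\end{proof}

\begin{claim}\label{cl:small}
Consider systems without marked blocks.
\begin{enumerate}
\item[(a)] If the cost is $0$, then every $I_l$ is a single vertex.
\item[(b)] If the cost is at most $1$, then $|H|\le2v(H)-3$ for every non-empty $H\subset\Gamma$.
\item[(c)] A diagram of cost $1$ consists of two coinciding squared paths.
\end{enumerate}
\end{claim}

\begin{proof}
Part (a) follows from~\eqref{eq:cost}. If the cost is $1$, then one $I_l$ is a squared path and the others are single vertices.

The inequality in (b) is clearly preserved when a block is attached at one vertex. Suppose that $C_l$ is attached along a squared path $I_l$. Let $H$ have $v_1$ old and $v_2$ new vertices. By Claim~\ref{cl:basic}(a), $H$ has at most $2(v_2+v(I_l))-3-|I_l|=2v_2$ new edges. This suffices if $v_1\ge2$. Otherwise $H\subset C_l$.

In a diagram, every edge lies in some $I_l$. So in (c) we have $\Gamma=I_l=C_l$, and $C_l$ is the last block. The earlier blocks form a system of cost $0$ and deficit $1$, that is, a single block.
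\end{proof}

\section{The low degree part}\label{sc:low}

For $|s|\le1$, put $w_s:=s\psi+s^2q_2$ on $\cC$, and $w_s:=0$ on other connected graphs. Extend $w_s$ multiplicatively over components, with $w_s(\varnothing)=1$. On $\cC$ we have $w_1=q$ and $|w_s(H)|\le A|s|n^{1-v(H)}$. Define
$$
U_s:=\sum_{|T|\le D_0}w_s(T)y_T,\qquad L_Y:=\sum_{S\subset F\cup Y}\bar y_S .
$$
Since $\sum_{S\subset H}y_S=p^{-|H|}\mathbf 1_{H\subset\bG}$, the variable $L_Y$ is the number of copies of $F\cup Y$ in $\bG$ divided by its mean. In particular, $L:=L_\varnothing=X/\E X$. Let $L_Y^{\le}$ and $L_Y^{>}$ be the parts of the sum with $|S|\le D$ and with $|S|>D$.

\begin{lemma}\label{lm:prod}
Let either $P=U_s$ with $n^{-2}\le|s|\le1$, or $P=L_Y^\le$ and $s=1$. There is a deterministic $\Xi>0$ such that
$$
\big\|PU_{-s/2}^2/\Xi-1\big\|_2=O(|s|n^{-0.1})\qquad\text{and}\qquad\ln\Xi=-\tfrac34\lambda s^2+O(s^2).
$$
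In the second case $\Xi$ does not depend on $Y$.
\end{lemma}

\subsection{A cluster expansion.}
Take a variable $z_C$ for each isomorphism type of connected graphs with at most $3D$ edges. Let $z_H$ be the product of the variables of the components of $H$. Declare the monomials orthogonal, with
$$
\|z_H\|^2:=\aut(H)\,\kappa^{|H|}(n-6D)^{-v(H)}.
$$
For a power series $P$ in these variables, let $P^{(j)}$ be its homogeneous part of degree $j$. For $x\ge0$, set
$$
[P]_x:=\sum_{j\ge0}\frac{x^j}{\sqrt{j!}}\|P^{(j)}\| .
$$
In multi-index notation, $\|z^\alpha\|^2=\binom\alpha\beta\|z^\beta\|^2\|z^{\alpha-\beta}\|^2$ and $\sum_{|\beta|=j}\binom\alpha\beta=\binom{|\alpha|}j$. The Cauchy--Schwarz inequality therefore gives the standard bound $\|P^{(j)}Q^{(k)}\|^2\le\binom{j+k}j\|P^{(j)}\|^2\|Q^{(k)}\|^2$. Hence $[PQ]_x\le[P]_x[Q]_x$.

Write $|P|$ for the series of the absolute values of the coefficients of $P$. Write $P\preceq Q$ if $|P|\le Q$ coefficientwise.

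Let $\Psi$ be the linear map that sends $z_H$ to $\bar y_H$ if $|H|\le3D$, and to $0$ otherwise. Since $\|\bar y_H\|_2\le\|z_H\|$ for such $H$, for every $r>0$ we have
\begin{equation}\label{eq:Psi}
\|\Psi P\|_2\le\sum_{0\le j\le3D}\|P^{(j)}\|\le\sum_{0\le j\le3D}r^{-j}[P]_{r\sqrt j}.
\end{equation}

Consider finitely many {\it polymers} $\gamma$, each with a non-empty vertex set in $[n]$ and a polynomial weight $\omega_\gamma$. For $W\subset[n]$, let $Z_W$ be the sum of $\prod\omega_\gamma$ over all families of vertex-disjoint polymers that avoid $W$. The following is the inductive bound of~\cite{GK}, carried out coefficientwise.

\begin{claim}\label{cl:cluster}
Suppose that $\sum_{\gamma\ni a,\,v(\gamma)=v}|\omega_\gamma|\preceq\Omega_v$ for all $a\in[n]$ and all $v$. Suppose also that $\epsilon(x):=\sum_ve^{v/100}[\Omega_v]_x$ is $o(1)$ at some $x_0>0$. Then there are series $\rho$ and $E$ such that, for all $W$ and all $x\le x_0$,
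$$
Z_W/Z_\varnothing\preceq(1+\rho)^{|W|},\quad[\rho]_x\le2\epsilon(x),\qquad Z_\varnothing=\exp\Big(\sum_\gamma\omega_\gamma+E\Big),\quad[E]_x=O(n\epsilon(x)^2).
$$
\end{claim}

\begin{proof}
Starting from $0$, iterate the map $\rho\mapsto\sum_{k\ge1}\beta^k$, where $\beta:=\sum_v\Omega_v(1+\rho)^v$. The iterates increase and satisfy $[\beta]_x\le\epsilon(x)$ and $[\rho]_x\le2\epsilon(x)$. Let $\rho$ be their limit, which is a fixed point. For $a\notin W$,
$$
\frac{Z_W}{Z_{W\cup\{a\}}}=1+\sum_{\gamma\ni a,\ \gamma\cap W=\varnothing}\omega_\gamma\,\frac{Z_{W\cup\gamma}}{Z_{W\cup\{a\}}}.
$$
By downward induction on $W$, the sum is $\preceq\beta$, so $Z_W$ is invertible and $Z_{W\cup\{a\}}/Z_W-1\preceq\rho$. Each ratio on the right differs from $1$ by $O(\epsilon(x))e^{v(\gamma)/100}$ in $[\cdot]_x$. Thus the logarithm of the right side differs from $\sum\omega_\gamma$ by $O(\epsilon(x)^2)$. Sum this over $W=[a-1]$, $a=1,\dots,n$.
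\end{proof}

\subsection{Proof of Lemma~\ref{lm:prod}.}
Let $(s_1,s_2,s_3):=(s,-s/2,-s/2)$. Throughout the proof, $0\le x\le n^{0.4}$.

\smallskip
{\bf 1. Polymers.} A {\it configuration} is a triple $(T_1,T_2,T_3)$ of graphs on $[n]$. Its coefficient is $\prod_aw_{s_a}(T_a)$. When $P=L_Y^\le$, we replace the first factor with $\mathbf 1_{T_1\subset F\cup Y}$. Let $\Gamma:=T_1\cup T_2\cup T_3$. From $y_f^2=\kappa+(\kappa-1)y_f$ we obtain
$$
y_{T_1}y_{T_2}y_{T_3}=\sum_H\eta_Hy_H,\qquad0\le\eta_H\le\kappa^{|T_1|+|T_2|+|T_3|-|\Gamma|},
$$
where $H\subset\Gamma$ contains all edges that are covered only once. The weight of the configuration is its coefficient times $\sum_H\eta_Hz_H$. It is multiplicative over the components of $\Gamma$.

A polymer is a non-empty configuration with non-zero coefficient, connected $\Gamma$, and $\sum_a|T_a|\le3D$. It is {\it marked} if $P=L_Y^\le$ and $T_1$ contains a chord. Let $Z$ be the sum over vertex-disjoint families of all polymers. Let $Z_W$ refer to the unmarked polymers only.

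As $U_{-s/2}$ is invariant under permutations of $[n]$, we have $PU_{-s/2}^2=\Psi Z'$. Here $Z'$ is the part of $Z$ that respects the size restrictions in the three factors.

We regard a polymer as a system with at most six layers. For this, in each $T_a$ weighted by $w_{s_a}$, move one half of every bowtie into an additional layer.

\smallskip
{\bf 2. Absolute bounds.} Let $\Omega$ and $\Omega'$ be the sums of $e^{V(\gamma)/20}|\omega_\gamma|$ over the unmarked and the marked polymers. We claim that, for $j\ge1$,
\begin{equation}\label{eq:Omega}
\begin{aligned}
\Omega^{(0)}&\le As^2n^{1/2},&\qquad\|\Omega^{(j)}\|^2&\le s^2A^jj!\,n^{3/2-j},\\
\Omega'^{(0)}&\le An^{-1/2},&\|\Omega'^{(j)}\|^2&\le A^jj!\,n^{1/2-j}.
\end{aligned}
\end{equation}
Group the pairs $(\gamma,H)$ by isomorphism type. The total absolute weight of a type with $\sigma$ automorphisms is at most $\sigma^{-1}e^{o(V)}n^{v(\Gamma)}\kappa^{-|\Gamma|}\prod_Cu(C)\kappa^{|C|}$, times $|s|$ for each non-empty $T_a$. If $H=\varnothing$, the polymer is a diagram. So Lemma~\ref{lm:diag} gives the bounds on the constant terms.

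Now let $j\ge1$. The inner product $\langle z_H,z_{H'}\rangle$ is $\kappa^{|H|}(n-6D)^{-v(H)}$ times the number of isomorphisms $H\to H'$. Each isomorphism glues two pairs $(\gamma,H)$ and $(\gamma',H')$ into a diagram with two sides. Each isomorphism class of diagrams arises from at most $\sigma\sigma'$ isomorphisms. Hence $\|\Omega^{(j)}\|^2$ is at most $s^2$ times the total value of the diagrams so obtained. The same holds for $\Omega'$, with $C_1$ marked.

These diagrams have $g\ge j-1$. Indeed, take a component of $H$ and the first block $C_l$ of the second side that meets it. Then $I_l$ has a component inside this component of $H$. Unless $C_l$ starts the second side, $I_l$ also has a further component, which meets an earlier block of that side.

Since $V^{j-1}e^{-V/8}\le8^jj!$, summing the bound of Lemma~\ref{lm:diag} over $h\ge1$, $g\ge j-1$, and $V$ proves~\eqref{eq:Omega}.

\smallskip
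{\bf 3. The linear term.} Call an unmarked polymer {\it main} if it has cost $0$, $d(\Gamma)\le2$, and $v(\Gamma)\le K$. By Claim~\ref{cl:small}(a), then $H=\Gamma\in\cC$. Either $H$ is one of the $T_a$, or it is a bowtie whose halves are two different $T_a$.

On averaging over the copies of $H$, the indicator $\mathbf 1_{T_1\subset F}$ becomes $q(T_1)=w_1(T_1)$. So the main polymers contribute to the coefficient of $z_H$ a multiple of
$$
\sum_aw_{s_a}(H)+\sum_{a\ne b}s_as_b\,q_2(H)=\Big(\sum_as_a\Big)\psi(H)+\Big(\sum_as_a\Big)^2q_2(H)=0 .
$$

Glue two polymers that are not main, of costs $t$ and $t'$, along a connected $H$. The resulting diagram has cost $t+t'+d(H)$. Suppose that this cost is at most $2$ and that $V\le K$. Then $t,t'\ge1$, since otherwise one of the polymers is main. By~\eqref{eq:cost}, the cost is at least $t+1$. Hence $t=1$ and $d(H)\le0$, which contradicts Claim~\ref{cl:small}(b).

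So $h+2g\ge3$ or $V>K$. By Lemma~\ref{lm:diag}, summing over the unmarked polymers,
\begin{equation}\label{eq:lin}
\Big\|\sum_\gamma\omega_\gamma^{(1)}\Big\|=O(|s|n^{-1/4}).
\end{equation}
Similarly, Claim~\ref{cl:small}(c) and Lemma~\ref{lm:diag} give
\begin{equation}\label{eq:const}
\sum_\gamma\omega_\gamma^{(0)}=\lambda\sum_{a<b}s_as_b+O(s^2)=-\tfrac34\lambda s^2+O(s^2).
\end{equation}

\smallskip
{\bf 4. Expansion.} The unmarked polymers are invariant under rotations of the cycle. So Claim~\ref{cl:cluster} applies with $\Omega_v=\frac vne^{-v/20}\Omega$, and~\eqref{eq:Omega} yields $\epsilon(x)\le A|s|(n^{-1/2}+n^{-3/4}x)$. Thus $[E]_x\le As^2(1+n^{-1/2}x^2)$. For $x\le n^{1/4}$, convexity in $x$ bounds the non-constant part of $E$ by $As^2n^{-1/4}x$.

Write $Z_\varnothing=\Xi e^R$, where $R$ has no constant term. By~\eqref{eq:const}, $\Xi$ is as claimed. By~\eqref{eq:Omega} and~\eqref{eq:lin},
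$$
[R]_x\le A|s|n^{-1/4}(x+x^2).
$$
A family contains at most $2i$ marked polymers. If they cover $W$, the unmarked ones contribute $Z_W$. Claim~\ref{cl:cluster} and~\eqref{eq:Omega} therefore give $Z=Z_\varnothing(1+R')$, where
$$
[R']_x\le(1+An^{-1/2}+An^{-1/4}x)^{2i}-1,
$$
and $R'=0$ if $P=U_s$.

Consequently, the constant term of $Z/\Xi-1$ is $O(|s|n^{-1/2})$. For $1\le j\le3D$ and $x=n^{0.1}\sqrt j$, we have $[Z/\Xi-1]_x\le3|s|e^{2j}$. Now~\eqref{eq:Psi} with $r=n^{0.1}$ gives $\|\Psi Z/\Xi-1\|_2=O(|s|n^{-0.1})$.

\smallskip
{\bf 5. Truncation.} Each configuration in $Z-Z'$ has $\sum_a|T_a|>D_0$, and hence total size at least $D_0/2$. So $Z-Z'\preceq e^{-D_0/40}\exp(\Omega+\Omega')$. For $j\le3D$,
$$
[\Omega+\Omega']_{2\sqrt j}\le A\sqrt n+An^{1/4}\sqrt j\le j/2+O(\sqrt n).
$$
By~\eqref{eq:Psi} with $r=2$, we get $\|\Psi(Z-Z')\|_2\le\exp(-D_0/40+O(\sqrt n))$. This is negligible compared with $|s|n^{-0.1}\Xi$.\qed

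\subsection{The logarithm of the low degree part.}

\begin{corol}\label{cor:low}
There is a deterministic $c_n=-\lambda/2+O(1)$ such that whp $L^\le>0$ and $\ln L^\le=\Phi_p(\bG)+c_n+o(1)$.
\end{corol}

\begin{proof}
Let $s_j:=(-1/2)^j$ and $j_0:=\lceil\log_2n\rceil$. Put $P_0:=L^\le$, and $P_j:=U_{s_j}$ for $j\ge1$. By Lemma~\ref{lm:prod}, Chebyshev's inequality, and the union bound, whp
$$
P_jP_{j+1}^2=\Xi_j\big(1+O(|s_j|n^{-0.05})\big)\quad\text{for all }0\le j<j_0 .
$$
In particular, $P_0>0$ and
$$
\frac{\ln|P_j|}{s_j}-\frac{\ln|P_{j+1}|}{s_{j+1}}=\frac{\ln\Xi_j}{s_j}+O(n^{-0.05}).
$$
For $s=s_{j_0}$, orthogonality and~\eqref{eq:q} give $\|U_s-1-s\Phi_p(\bG)\|_2^2=O(s^4n)$. So $s^{-1}\ln|U_s|=\Phi_p(\bG)+o_P(1)$. Summing over $j$ proves the statement, with
$$
c_n:=\sum_{j<j_0}\frac{\ln\Xi_j}{s_j}=-\frac34\lambda\sum_{j<j_0}s_j+O(1)=-\frac\lambda2+O(1).\qedhere
$$
\end{proof}

\section{The high degree part}\label{sc:high}

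From now on $U:=U_{-1/2}$ and $w:=w_{-1/2}$. We let $\Xi=e^{-3\lambda/4+O(1)}$ be the number given by Lemma~\ref{lm:prod} for $P=L^\le$.

\begin{lemma}\label{lm:cond}
If $J$ is edge-disjoint from $F$ and has maximum degree at most $4$, then
$$
\E(U^2\mid F\cup J\subset\bG)\le A^{|J|+1}\,\Xi .
$$
\end{lemma}

\begin{proof}
Put $F^*:=F\cup J$ and $\delta:=1/100$. Let $P$ be a non-empty connected subgraph of a member of $\cC$. Give each embedding of $P$ in $F^*$ a factor $\alpha$ for every edge sent to $J$. By Claim~\ref{cl:basic}(d), for a small enough constant $\alpha>0$,
\begin{equation}\label{eq:emb}
\text{the embeddings with one prescribed image have total weight at most }A^{d(P)}e^{\delta v(P)}.
\end{equation}

For $0\le\zeta\le\delta$, let $w^+(T):=|w(T)|e^{\zeta v(T)}$. We first prove that
\begin{equation}\label{eq:pairs}
\sum_{(T,T')}w^+(T)w^+(T')\kappa^{|T|+|T'|-|T\setminus F^*|}\le A^{|J|+1}\exp\Big(\sum_{C\in\cC}w^+(C)^2\kappa^{|C|}\Big).
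\end{equation}
The sum is over pairs with $T\setminus F^*=T'\setminus F^*$ such that no component of $T$ or $T'$ lies in $F^*$.

Multiply each term by $\alpha^{|T\cap J|+|T'\cap J|}$, which loses a factor of at most $\alpha^{-2|J|}$. The terms are multiplicative over the components of $T\cup T'$. So their sum is at most the exponential of the sum over connected pairs. The connected pairs without edges of $F^*$ have $T=T'\in\cC$, and they give the exponent in~\eqref{eq:pairs}. We show that the other connected pairs contribute $O(1)$.

Let $S:=T\cap F^*$ and $S':=T'\cap F^*$. By symmetry, we may assume that
$$
t:=d(T')+d(S)\ge d(T)+d(S').
$$
Then $t\ge2$, since $T$, $T'$, and $S\cup S'$ are non-empty. The pair is determined by $T$ and $S'$, and $T\cup S'$ is connected. For a large constant $M$, assign the following weights to the components $C$ of $T$, where $S_C:=C\cap F^*$, and to the components $P$ of $S'$:
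$$
\mu(C):=\frac{|w(C)|}M\,\alpha^{|C\cap J|}e^{-v(C)/10+v(S_C)/5}\kappa^{|S_C|}\Big(\frac{\sqrt n}M\Big)^{d(S_C)},\qquad\mu'(P):=\frac{\alpha^{|P\cap J|}e^{-v(P)/10}}{M^{d(P)}} .
$$
We have $v(T)\le v(S)+v(T')$ and $v(S')\le v(T')$. Also, $w^+(T')\kappa^{|T'|}\le(M/\sqrt n)^{d(T')}e^{-0.8v(T')}$ by~\eqref{eq:q}. So the term of the pair is at most
$$
(M^2/\sqrt n)^t\prod_C\mu(C)\prod_P\mu'(P).
$$

Fix the type of $C$, its subgraph $S_C$, and the image of one vertex. By~\eqref{eq:emb}, the weighted number of placements of $C$ is at most $n^{v(C)-1-\rk(S_C)}A^{d(S_C)}e^{\delta v(S_C)}$. Furthermore,
$$
\kappa^{|S_C|}n^{d(S_C)/2-\rk(S_C)}\le A^{d(S_C)}e^{-0.45v(S_C)} .
$$
Count types and subgraphs by Claim~\ref{cl:basic}(b,c), treating the halves of a bowtie separately. For large $M$ and every $a\in[n]$, we obtain
$$
\sum_{C\ni a}\mu(C)e^{\delta v(C)}+\sum_{P\ni a}\mu'(P)e^{\delta v(P)}\le\delta .
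$$
A connected family of these objects is spanned by a tree in which adjacent objects intersect. By induction on the depth, the trees whose root contains $a$ have total weight at most $\delta$. Thus the pairs in question contribute at most $2n(M^2/\sqrt n)^2=O(1)$. This proves~\eqref{eq:pairs}.

Let $\tilde U$ be defined as $U$, but without the restriction $|T|\le D_0$. If $F^*\subset\bG$, then
$$
\tilde U=\sum_Tw(T)\kappa^{|T\cap F^*|}y_{T\setminus F^*} .
$$
Sum first over the components of $T$ that lie in $F$. We have $\sum_{C\in\cC,\,C\subset F}w(C)\kappa^{|C|}=-\lambda/2+O(1)$. So Claim~\ref{cl:cluster}, with constant weights and $\epsilon=O(n^{-1/2})$, bounds the result in absolute value by $Ae^{-\lambda/2+\zeta v}$. Here $\zeta=O(n^{-1/2})$, and $v$ is the number of vertices in the other components.

Next, sum the absolute values over the components that lie in $F^*$ and use an edge of $J$. By~\eqref{eq:q} and~\eqref{eq:emb}, this gives at most $\alpha^{-|J|}e^{|J|}$. Orthogonality and~\eqref{eq:pairs} now yield
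$$
\E(\tilde U^2\mid F^*\subset\bG)\le A^{|J|+1}e^{-\lambda}e^{\lambda/4}.
$$
Finally, the coefficients of $\tilde U-U$ are dominated by $e^{-\delta D_0/2}w^+(T)$ with $\zeta=\delta$. The same argument, with absolute values throughout, bounds its conditional second moment by $A^{|J|}\exp(-\delta D_0+O(\sqrt n))$.
\end{proof}

\begin{lemma}\label{lm:high}
$\|L_Y^>U\|_2^2=O(n^{2i}\,\Xi/\E X)$.
\end{lemma}

\begin{proof}
Take two independent random copies $F_1\cup Y_1$ and $F_2\cup Y_2$ of $F\cup Y$. The left side is the mean of
$$
\sum_{S_1,S_2}\ \sum_{|T|,|T'|\le D_0}w(T)w(T')\,\E(y_{S_1}y_{S_2}y_Ty_{T'}),
$$
where $S_a\subset F_a\cup Y_a$ and $|S_a|>D$. The expectations are non-negative, and they vanish unless $S_1\triangle S_2\subset T\cup T'$. Let $\ell:=|F_1\cap F_2|$.

If $\ell\le D/2$, all terms vanish.

If $D/2<\ell\le2n-n/\ln n$, take absolute values and drop the restrictions on $|S_a|$. Since $|y_f|\le\kappa$, the sum is at most $n^{O(D_0)}p^{-\ell}$. These pairs are negligible by Lemma~\ref{lm:overlap}(i).

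If $F_2$ is near $F_1$, dropping the restrictions on $|S_a|$ changes the sum by at most $n^{O(D)}$. This is negligible too, since by Lemma~\ref{lm:overlap}(ii) only $e^{O(n)}$ of the $(n-1)!/2$ copies are near $F_1$. The unrestricted sum is at most $p^{-4n-4i}\,\E(U^2\mathbf 1_{F_1\cup F_2\subset\bG})$. So the near pairs contribute at most
$$
\frac{p^{-4i}}{\E X}\sum_{F'\text{ near }F}p^{|F'\setminus F|}\,\E(U^2\mid F\cup F'\subset\bG).
$$
Apply Lemmas~\ref{lm:cond} and~\ref{lm:overlap}(ii).
\end{proof}

\section{Proofs of Theorems~\ref{th:hit} and~\ref{th:count}}\label{sc:proof}

Give the edges of $K_n$ independent arrival times, uniform on $[0,1]$, and let $\bG_p$ be the graph at time $p$. This generates the random graph process. Let
$$
p_\pm:=p_*\exp(\pm n^{-0.7}),\qquad\bG:=\bG_{p_+},\qquad X:=X(\bG).
$$
We apply the results of the previous sections with $p=p_+$.

\subsection{The copies at time $p_+$.}
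A swap of a copy of $F$ in $\bG$ is {\it available} if both its chords are in $\bG$. A copy is {\it regular} if its available swaps are scattered and every copy in $\bG$ near it is simple with respect to it. If a regular copy has $k$ available swaps, then exactly $2^k$ copies in $\bG$ are near it. We call this set of copies a {\it $k$-cube}. The union of a $k$-cube has $2n+2k$ edges and its intersection has $2n-2k$ edges.

\begin{claim}\label{cl:struct}
The following statements hold.
\begin{enumerate}
\item[(a)] $\ln X=\ln\E X+c_n+\Phi_{p_+}(\bG)+o_P(1)=2n^{0.3}+O_P(n^{1/4})$.
\item[(b)] Whp any two copies in $\bG$ are near or share at most $D$ edges. There are $O_P(X)$ near pairs.
\item[(c)] For every fixed $k\ge0$, the number of $k$-cubes is $\big(e^{-e}(e/2)^k/k!+o_P(1)\big)X$.
\end{enumerate}
\end{claim}

\begin{proof}
By~\eqref{eq:lambda} and Corollary~\ref{cor:low}, $\ln(L^\le\E X)=2n^{0.3}+O_P(n^{1/4})$. Fix $i$, and let $L_i$ be the average of $L_Y$ over all scattered $i$-sets of swaps. By the triangle inequality, Lemmas~\ref{lm:prod} and~\ref{lm:high} hold for $L_i$ as well. Hence $U^2=(1+o_P(1))\Xi/L^\le$, and
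$$
L_i^\le/L^\le=1+o_P(1),\qquad(L_i^>/L^\le)^2=O_P\big(n^{2i}/(L^\le\E X)\big)=o_P(1).
$$
The case $i=0$ proves (a). There are $(1+o(1))n^i/i!$ scattered $i$-sets, and $np_+^2\to e$. So the number of pairs consisting of a copy in $\bG$ and a scattered $i$-set of its available swaps is $(e^i/i!+o_P(1))X$.

Let $\mathcal J$ be a family of graphs $J$ as in Lemma~\ref{lm:cond}, invariant under the automorphisms of $F$. Count the copies of $F$ in $\bG$ together with an extension in $\bG$ by a member of $\mathcal J$. Apply Markov's inequality to this count multiplied by $U^2$. Since $U^2X=(1+o_P(1))\Xi\,\E X$, Lemma~\ref{lm:cond} shows that the count is
\begin{equation}\label{eq:first}
O_P\Big(X\sum_{J\in\mathcal J}(Ap_+)^{|J|}\Big).
\end{equation}
Together with Lemma~\ref{lm:overlap}(ii), this bounds the number of near pairs. The first part of (b) follows from Lemma~\ref{lm:overlap}(i), since $(\E X)^2=e^{O(\sqrt n)}$. It implies that nearness is an equivalence relation on the copies in $\bG$. So distinct cubes are disjoint.

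Now consider the $i$-sets of swaps that are not scattered. A chain of $t$ swaps linked by common chords has $t+1$ chords. The sum in~\eqref{eq:first} over these sets is therefore $O(np_+^3+n^{1.6}p_+^4)=o(1)$. Thus, for a uniformly random copy in $\bG$, the $i$-th binomial moment of the number of available swaps tends to $e^i/i!$ in probability. Hence $(e^{-e}e^k/k!+o_P(1))X$ copies have exactly $k$ available swaps.

By~\eqref{eq:first} and Lemma~\ref{lm:overlap}(ii), all but $o_P(X)$ copies are regular. Dividing by $2^k$ gives (c).
\end{proof}

\subsection{The statistic along the process.}

\begin{claim}\label{cl:Phi}
Uniformly over $p\in[p_-,p_+]$,
$$
\Phi_{p_*}(\bG_p)=\Phi_{p_+}(\bG)+2n\ln(p/p_*)+o_P(1).
$$
\end{claim}

\begin{proof}
Evaluate each $y_I$ at $\bG_p$, with the parameter $p$. As $p$ decreases, it is a martingale. The increment of $\Phi_p(\bG_p)$ over the whole interval has variance $O(Kn^{-0.7}\lambda)=o(1)$. By Doob's inequality, $\Phi_p(\bG_p)=\Phi_{p_+}(\bG)+o_P(1)$ uniformly.

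Put $\varepsilon:=p/p_*-1=O(n^{-0.7})$. Substitute $\mathbf 1_{f\in\bG_p}/p_*-1=(1+\varepsilon)y_f+\varepsilon$ into $\Phi_{p_*}(\bG_p)-\Phi_p(\bG_p)$ and expand. We have $\sum_{H\in\cC}|\psi(H)|\le nK^{O(1)}$, and single edges contribute exactly $2n$ to this sum. So the constant term is $2n\varepsilon+o(1)=2n\ln(p/p_*)+o(1)$.

The remaining terms are multiples of $\bar y_I$, for non-empty subgraphs $I$ of members of $\cC$. The suprema of their coefficients add up to at most $n^{0.3}K^{O(1)}$ in absolute value. By Claim~\ref{cl:basic}(d), applied after deleting the central vertex in the case of a bowtie, $\aut(I)\le K^{O(d(I))}$. Hence
$$
\|\bar y_I\|_2^2\le K^{O(d(I))}n^{-c(I)-d(I)/2}\le K^{O(1)}n^{-3/2}.
$$
By Doob's inequality, the supremum of the remaining terms has expectation at most $K^{O(1)}n^{-0.45}$.
\end{proof}

\subsection{Deleting edges.}
Put $\nu(p):=X\cdot(p/p_+)^{2n}$ and $a_n:=\exp\big(c_n+\frac\Lambda2\sqrt{n/e}\big)=\Theta(1)$. By Claims~\ref{cl:struct}(a) and~\ref{cl:Phi}, uniformly over $p\in[p_-,p_+]$,
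\begin{equation}\label{eq:nu}
\ln\nu(p)=\ln a_n+\Phi_{p_*}(\bG_p)+o_P(1)=2n\ln(p/p_*)+O_P(n^{1/4}).
\end{equation}
Let $\theta$ and $\hat\theta$ be the arrival times of the edges with numbers $\tau$ and $\hat\tau$.

\begin{proof}[Proof of Theorem~\ref{th:hit}]
Condition on a graph $\bG$ that satisfies Claim~\ref{cl:struct}. Its edges have independent arrival times, uniform on $[0,p_+]$. We measure time by $\nu$. Fix $k_0$ and $\nu_0$.

Take a fixed number of distinct cubes of dimensions at most $k_0$, and fix times $\nu_1,\nu_2,\ldots>0$ for them. Their unions pairwise share $O(D)$ edges, and $(p/p_+)^D=1-o(1)$ at all these times. So the probability that each union has arrived by its time is $(1+o(1))\prod_l(\nu_l/X)$.

By Claim~\ref{cl:struct}(c) and the method of factorial moments, the arrival times of the unions of the $k$-cubes, for $k=0,\dots,k_0$, converge to independent Poisson processes on $(0,\infty)$ with intensities $e^{-e}(e/2)^k/k!$.

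The expected number of these cubes whose intersection arrives by time $\nu_0$, and strictly before their union, is $o(1)$. So whp the $2^k$ copies of each of them appear simultaneously. All other copies form a fraction of $X$ that tends to $0$ as $n\to\infty$ and then $k_0\to\infty$. Each of them is present at time $\nu_0$ with probability $\nu_0/X$, so they can be ignored.

The intensities add up to $e^{-e/2}$. We conclude that, uniformly over $x>0$,
\begin{equation}\label{eq:law}
\Prob\big(\nu(\theta)>x,\ X(G_\tau)=2^k\mid\bG\big)=\exp(-xe^{-e/2})\cdot e^{-e/2}\frac{(e/2)^k}{k!}+o_P(1).
\end{equation}

By~\eqref{eq:nu}, whp $\nu$ tends to $0$ at the arrival of the edge with number $\lceil m_-\rceil$, and to $\infty$ at the arrival of the edge with number $\lfloor m_+\rfloor$. Since $\nu$ is continuous and increasing, \eqref{eq:nu} also gives $\nu(\hat\theta)=(1+o_P(1))a_n$.

By the Chernoff bound, whp every time interval of length $x\le n^{-1.4}$ contains $Nx+o(\sqrt n)$ arrivals. Therefore
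$$
\tau-\hat\tau=\frac{Np_*}{2n}\Big(\ln\frac{\nu(\theta)}{a_n}+o_P(1)\Big)=\frac{\sqrt{en}}4\Big(\ln\frac{\nu(\theta)}{a_n}+o_P(1)\Big).
$$
It remains to apply~\eqref{eq:law} with $x=a_ne^t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
Given $\bG$, the ratio $X(\bG_p)/\nu(p)$ is a martingale as $p$ decreases, and it starts from $1$. By Claim~\ref{cl:struct}(b), for $p\ge p_-$ its conditional second moment is at most
$$
(p_+/p)^D+O_P(1)/\nu(p)=1+o(1)+O_P(1)/\nu(p).
$$
By Doob's inequality, the ratio is $1+o_P(1)$ uniformly over all $p\le p_+$ with $\nu(p)\ge b_n$.

We may assume that $b_n\le\ln n$. By~\eqref{eq:law} and the bound on the number of arrivals above, whp this range of $p$ covers all $m\in[\tau+b_n\sqrt n,m_+]$. Now use~\eqref{eq:nu}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The threshold $p_c(F)$ is the median of $\theta$. By~\eqref{eq:nu} and~\eqref{eq:law}, $\theta=p_*+O_P(n^{-5/4})$. Stirling's formula gives $p_*=\sqrt{e/n}+\Lambda/(4n)+O(n^{-3/2}\ln n)$.
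\end{proof}

\section{Remaining challenges}\label{sc:open}

We have shown that $a_n$ is bounded away from $0$ and $\infty$, but we have not computed it. We expect that it converges. Finding the limit amounts to evaluating the terms $O(s^2)$ in Lemma~\ref{lm:prod}.

Our results concern only the square. For the $k$-th power of a cycle, a swap still needs just two chords. When $k\ge3$, a planted copy therefore has about $n^{1-2/k}$ available swaps at the threshold, and Lemma~\ref{lm:overlap}(ii) fails.

It would also be interesting to prove hitting time theorems for the cubic graphs considered in~\cite{Zh}, such as the hexagonal lattice. For them the analogue of $\lambda$ has order $n^{2/3}$, so more terms would have to be cancelled in Lemma~\ref{lm:prod}.

\end{document}
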